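\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{prob}[teo]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\newtheorem{es}[teo]{Example}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\SS{{\mathbb S}}
\def\BBB{{\mathrm B}}
\def\HHH{{\mathrm H}}
\def\UUU{{\mathrm U}}
\def\EE{{\mathcal E}}
\def\PP{{\mathcal P}}
\def\WW{{\mathcal W}}
\def\Vol{{\mathrm{Vol}}}
\def\eps{\varepsilon}
\def\bb{{\mathsf b}}

\begin{document}

\title[The Willmore Inequality in Every Even Dimension]
{M\"obius Invariant Curvature Functionals and the Willmore Inequality in Every Even Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Graham and Reichert defined a conformally invariant energy for closed submanifolds of any even dimension $n$, which generalizes the Willmore energy but is unbounded from below already for $n=4$. We prove that, for every even $n\geq4$ and in every codimension, adding a fixed multiple of the $n$--th power of the trace--free second fundamental form produces a M\"obius invariant energy whose minimizers are exactly the round spheres and which controls the critical norm
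$$
\int_M\vert\nabla^{n/2-1}\BBB\vert^2+\vert\BBB\vert^n\,d\mu
$$
of the second fundamental form $\BBB$. The same holds for every local M\"obius invariant with positive leading coefficient. We also show that the gradient flows of these energies are smooth for all times and converge to round spheres, when the initial energy is close to the minimum.
\end{abstract}

\maketitle

\section{Introduction}

In~\cite{GR} Graham and Reichert associated a conformally invariant energy $\EE_{GR}$ to every closed submanifold of even dimension $n$. For $n=2$ it is a multiple of the Willmore energy, which is minimized by the round spheres and bounds the curvature in $L^2$ on surfaces of given genus. For $n=4$ both properties are lost, since $\EE_{GR}$ is unbounded from below (see~\cite{GR,Mar}). This raises the following question:

\smallskip

{\em Is there, in every even dimension, a local M\"obius invariant energy which is minimized exactly by the round spheres and controls the second fundamental form in the critical Sobolev norm?}

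\bigskip

Let us explain the terms of the question and what is known about it.

By a local energy we mean a {\em polynomial functional}, the integral of a fixed linear combination of complete contractions of the second fundamental form $\BBB$ and its covariant derivatives. The critical norm is the scale invariant quantity
\begin{equation}\label{crit}
\int_M\vert\nabla^{n/2-1}\BBB\vert^2+\vert\BBB\vert^n\,d\mu\,.
\end{equation}
A bound of this kind is the starting point of the compactness theory of Martino and Rivi\`ere~\cite{MR} for generalized Willmore energies.

Invariants which contain no derivatives and are minimized by the spheres exist in every even dimension, for instance the integral of $\vert\UUU\vert^n$, where $\UUU$ is the trace--free part of $\BBB$ (see also~\cite{MN}). They cannot control~\eqref{crit}. In dimension four $\EE_{GR}$ is known explicitly (see~\cite{Guv,GR,Zha}), and corrected energies which are bounded from below or coercive have been obtained from its formula, see~\cite{GR,Mar,BLMR}. For $n\geq6$ we are not aware of any answer. The difficulty is that the mean curvature $\HHH$ is not M\"obius invariant. Hence, no large multiple of $\vert\BBB\vert^n$ can be added to absorb terms like $\vert\HHH\vert^2\vert\nabla\UUU\vert^2$, whose signs must be determined without knowing the integrand.

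The question then takes the following form.

\begin{prob}\label{problem}
For every even $n\geq4$ and every $m\geq1$, find a M\"obius invariant polynomial functional $\WW$ on the closed connected $n$--dimensional submanifolds of $\R^{n+m}$, minimized only by the round spheres, such that~\eqref{crit} is bounded by $C\bigl(1+\WW(M)-\WW(\SS^n)\bigr)$.
\end{prob}

We will see that a solution is
$$
\WW=(-1)^{n/2}\EE_{GR}+\beta\int_M\vert\UUU\vert^n\,d\mu
$$
for every large $\beta$. More generally, a M\"obius invariant polynomial functional can be corrected in this way if and only if its leading coefficient is positive. Without any correction, it is then minimized by the spheres among the submanifolds with $\Vert\UUU\Vert_{L^n}$ small.

\smallskip

The method comes from the proof by Eminenti and Mantegazza~\cite{EM} of a conjecture of De~Giorgi on the functionals $\int_M1+\vert\nabla^k\eta\vert^2\,d\mu$, where $\eta$ is the squared distance from $M$. They write $\nabla^k\eta$ as a polynomial in $\BBB$ and its derivatives, and single out the highest derivative and the pure power $\vert\BBB\vert^{2k-4}$. All the other terms are then handled by interpolation inequalities whose constants do not depend on the submanifold, as in~\cite{Man}. Their theorem requires $k>[n/2]+2$, while we work at the critical order $k=n/2+2$. Indeed, $\WW$ turns out to be comparable to $\int_M\vert\nabla^{n/2+2}\eta\vert^2\,d\mu$.

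In Section~\ref{poly} we adapt this scheme by expanding in powers of $\UUU$, so that the pure power becomes the invariant $\vert\UUU\vert^n$. The terms which interpolation cannot absorb are quadratic in $\UUU$, and we show that they can be read off on the unit sphere. In Section~\ref{moeb} M\"obius invariance forces all of them to be positive, which solves Problem~\ref{problem}. In Section~\ref{flows} the same estimates extend to every even dimension the theorem of Kuwert and Sch\"atzle~\cite{KS1} on the Willmore flow with small energy.

\section{Polynomial Functionals of the Second Fundamental Form}\label{poly}

We fix an even $n\geq4$ and $m\geq1$, and we set $\ell=n/2-1$. A {\em submanifold} is a smooth immersion $\varphi:M\to\R^{n+m}$ of a closed connected $n$--manifold, with induced metric $g$ and measure $\mu$. We write
$$
\BBB=\UUU+\HHH g\,,\qquad \HHH=\tfrac1n\,{\mathrm{tr}}\,\BBB\,.
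$$
The connection $\nabla$ acts on normal valued tensors, $\Delta=\nabla_i\nabla_i$, and $*$ denotes a combination of contractions. Unless otherwise stated, the positive constants $c$, $C$ do not depend on the submanifold.

The Codazzi equation and its trace read
\begin{equation}\label{codazzi}
\nabla_k\UUU_{ij}-\nabla_i\UUU_{kj}=\nabla_i\HHH\,g_{kj}-\nabla_k\HHH\,g_{ij}\,,
\qquad \nabla_i\UUU_{ij}=(n-1)\nabla_j\HHH\,,
\end{equation}
and the curvatures of the tangent and normal bundles are
\begin{equation}\label{gauss}
R_{ijkl}=\vert\HHH\vert^2(g_{ik}g_{jl}-g_{il}g_{jk})+\HHH*\UUU+\UUU*\UUU\,,\qquad
R^\perp=\UUU*\UUU\,.
\end{equation}

We will use two classical tools.

\begin{prop}\label{tools}
For every normal valued tensor $T$, $s\geq1$, $0\leq a\leq s$ and $w=2s+2$,
\begin{equation}\label{ham}
\Vert\nabla^aT\Vert_{w/(a+1)}\leq C\,\Vert\nabla^sT\Vert_2^{a/s}\,\Vert T\Vert_w^{1-a/s}\,.
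\end{equation}
For every Lipschitz function $f\geq0$ and $q>n$, setting $F=\vert\nabla f\vert+\vert\HHH\vert f$,
\begin{equation}\label{ms}
\Vert f\Vert_{\frac n{n-1}}\leq C\Vert F\Vert_1\,,\qquad
\Vert f\Vert_{\frac{2n}{n-2}}\leq C\Vert F\Vert_2\,,\qquad
\sup f\leq C\,\Vol^{\frac1n-\frac1q}\Vert F\Vert_q\,.
\end{equation}
\end{prop}

Inequality~\eqref{ham} is Hamilton's~\cite[Section~12]{Ham}, and its proof is an integration by parts, valid for normal valued tensors. The first inequality in~\eqref{ms} is that of Michael and Simon~\cite{MS}, and the second follows by applying it to $f^{2(n-1)/(n-2)}$. Applied to $(f-t)_+$, it shows that $y(t)=\int_M(f-t)_+\,d\mu$ satisfies $y\leq C\Vert F\Vert_q(-y')^{1+1/n-1/q}$, which gives the third.

\smallskip

A {\em term} of {\em weight} $w$ and {\em degree} $N$ is a contraction of
$$
\HHH^{\otimes b}\otimes\nabla^{a_1}\UUU\otimes\dots\otimes\nabla^{a_N}\UUU\,,\qquad
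b+\sum_{i=1}^N(a_i+1)=w\,,
$$
where tangent indices are paired with tangent ones and normal indices with normal ones. Its norm is bounded by a multiple of the {\em monomial}
$$
\vert\BBB\vert^b\,\vert\nabla^{a_1}\UUU\vert\cdots\vert\nabla^{a_N}\UUU\vert\,,
$$
to which we assign the same weight and degree. By~\eqref{codazzi}, $\nabla\HHH$ is a term of degree one, so every contraction of $\BBB$ and its derivatives is a combination of terms.

A {\em polynomial functional of weight $w$} is the integral of a fixed linear combination of scalar terms of weight $w$. We write $\PP\equiv\PP'$ if $\PP-\PP'$ can be written using only terms of degree at least three.

Let $D^{2i}=\Delta^i$ and $D^{2i+1}=\nabla\Delta^i$. For $s\geq1$ we define the following functionals of weight $2s+2$,
\begin{gather*}
E_{s,r}=\int_M\vert\HHH\vert^{2(s-r)}\vert D^r\UUU\vert^2\,d\mu\,,\qquad
F_{s,r}=\int_M\vert\HHH\vert^{2(s-r-1)}\vert\langle D^r\UUU,\HHH\rangle\vert^2\,d\mu\,,\\
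Q_s=\sum_{a=0}^s\int_M\vert\BBB\vert^{2(s-a)}\vert\nabla^a\UUU\vert^2\,d\mu\,,\qquad
\widetilde Q_s=\sum_{r=0}^sE_{s,r}\,,\qquad
X_s=\int_M\vert\UUU\vert^{2s+2}\,d\mu\,.
\end{gather*}
Notice that $X_s\leq Q_s$, $\widetilde Q_s\leq CQ_s$ and $X_\ell=\Vert\UUU\Vert_n^n$.

\begin{prop}\label{normal}
For every polynomial functional $\PP$ of weight $2s+2$ there are constants $e$, $c_r$, $d_r$, with $d_r=0$ if $m=1$, such that
\begin{equation}\label{nf}
\PP\equiv e\int_M\vert\HHH\vert^{2s+2}\,d\mu+\sum_{r=0}^sc_rE_{s,r}+\sum_{r=0}^{s-1}d_rF_{s,r}\,.
\end{equation}
\end{prop}

\begin{proof}
The only scalar term of degree zero is $\vert\HHH\vert^{2s+2}$. A scalar term of degree one without derivatives vanishes, since $\UUU$ is trace--free. If it contains a derivative, an integration by parts moves it onto the factors $\HHH$ and raises the degree to two.

In a scalar term of degree two the number of derivatives is even, say $2r$. The normal indices of the two factors $\UUU$ are paired by one of the symmetric forms
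$$
\bb=\vert\HHH\vert^{2(s-r)}\langle\cdot\,,\cdot\rangle\,,\qquad
\bb=\vert\HHH\vert^{2(s-r-1)}\langle\cdot\,,\HHH\rangle\langle\cdot\,,\HHH\rangle\,.
$$
The second occurs only for $r<s$, and coincides with the first if $m=1$.

We proceed by induction on $r$, the case $r=0$ being clear. For $r\geq1$ we write $\sim$ for equality of the integrals, up to terms of degree at least three and terms of degree two with fewer derivatives. Up to $\sim$ we can integrate by parts ignoring $\bb$, since $\nabla\bb$ has degree one, and we can commute derivatives, by~\eqref{gauss}. Hence, according to whether two, one or none of the tangent indices of the first $\UUU$ are contracted with those of the second, a nonzero term is equivalent, up to the sign, to one of
\begin{gather*}
J_2=\bb(\UUU_{ij},\Delta^r\UUU_{ij})\,,\qquad
J_1=\bb(\nabla_i\UUU_{ik},\Delta^{r-1}\nabla_j\UUU_{jk})\,,\\
J_0=\bb(\nabla_i\nabla_j\UUU_{ij},\Delta^{r-2}\nabla_k\nabla_l\UUU_{kl})\qquad(r\geq2)\,.
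\end{gather*}
Let $J=\bb(\nabla_i\HHH,\Delta^{r-1}\nabla_i\HHH)$. By the second equation in~\eqref{codazzi}, $J_1=(n-1)^2J$ and $J_0\sim-(n-1)^2J$. Applying $\nabla_k$ to the first equation in~\eqref{codazzi} we get
$$
\Delta\UUU_{ij}=n\nabla_i\nabla_j\HHH-\Delta\HHH\,g_{ij}+R*\UUU+R^\perp*\UUU+R^\perp*\HHH\,,
$$
so that
$$
J_2\sim n\,\bb(\UUU_{ij},\Delta^{r-1}\nabla_i\nabla_j\HHH)\sim-n(n-1)J\,.
$$
Thus all three are equivalent to multiples of $J_2\sim(-1)^r\bb(D^r\UUU,D^r\UUU)$, whose integral is $\pm E_{s,r}$ or $\pm F_{s,r}$.
\end{proof}

The terms of higher degree are dominated by the quadratic ones and by the pure power $X_s$.

\begin{prop}\label{rest}
Let $f$ be a monomial of weight $2s+2$ and degree $N\geq2$, with all $a_i\leq s$. Then $\int_Mf\,d\mu\leq CQ_s$. If $N\geq3$, for every $\eps>0$ we have
$$
\int_Mf\,d\mu\leq\eps Q_s+C_\eps X_s\,.
$$
Moreover, if $\PP\equiv\PP'$ have weight $2s+2$, then $\vert\PP-\PP'\vert\leq\eps Q_s+C_\eps X_s$.
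\end{prop}

\begin{proof}
Let $w=2s+2$. As $\sum_i(a_i+1)/w\leq1\leq N/2$, we can choose exponents $p_i\in[2,w/(a_i+1)]$ with $\sum_i1/p_i=1$. By H\"older's inequality,
$$
\int_Mf\,d\mu\leq\prod_{i=1}^NI_i^{1/p_i}\,,\qquad
I_i=\int_M\vert\BBB\vert^{w-p_i(a_i+1)}\vert\nabla^{a_i}\UUU\vert^{p_i}\,d\mu\,.
$$
If $p_i=2$ we have $I_i\leq Q_s$. If $p_i>2$, then $a_i<s$ and we write $p_i=2(1-\vartheta)+\vartheta w/(a_i+1)$ with $\vartheta\in(0,1]$. Using H\"older's inequality again and then~\eqref{ham},
$$
I_i\leq Q_s^{1-\vartheta}\Bigl(\int_M\vert\nabla^{a_i}\UUU\vert^{\frac w{a_i+1}}\,d\mu\Bigr)^\vartheta
\leq C\,Q_s^{1-\vartheta}\bigl(Q_s^{1-\gamma}X_s^\gamma\bigr)^\vartheta\,,\qquad
\gamma=\frac{s-a_i}{s(a_i+1)}>0\,.
$$
Hence $\int_Mf\,d\mu\leq CQ_s^{1-\sigma}X_s^\sigma$ for some $\sigma\in[0,1]$. When $N\geq3$ some $p_i$ exceeds $2$, so $\sigma>0$ and we conclude by Young's inequality.

For the last claim, suppose that a term of degree at least three contains a factor $\nabla^a\UUU$ with $a>s$. We integrate by parts $a-s$ times. The degree does not decrease and the other factors then have total weight $s+1$, so no derivative of order larger than $s$ is left.
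\end{proof}

\begin{prop}\label{sobolev}
For every $s\geq1$,
\begin{equation}\label{absorb}
X_s\leq C\Vert\UUU\Vert_n^2\,Q_s\,,\qquad Q_s\leq C\,\Vol^{2/n}\,Q_{s+1}\,.
\end{equation}
If $f$ is a monomial of weight $w$ and positive degree, $q=n+2$ and $2s+2=q(w+1)$, then
\begin{equation}\label{sup}
\sup f\leq C\,\Vol^{\frac1n-\frac1q}\,Q_s^{1/q}\,.
\end{equation}
\end{prop}

\begin{proof}
By H\"older's inequality and~\eqref{ms},
$$
X_s\leq\Vert\UUU\Vert_n^2\,\bigl\Vert\vert\UUU\vert^s\bigr\Vert_{\frac{2n}{n-2}}^2
\leq C\Vert\UUU\Vert_n^2\int_M\vert\UUU\vert^{2s-2}\vert\nabla\UUU\vert^2+\vert\HHH\vert^2\vert\UUU\vert^{2s}\,d\mu
\leq C\Vert\UUU\Vert_n^2\,Q_s\,.
$$
Let now $f$ be a monomial of weight $w$ and positive degree. As $\vert\nabla\BBB\vert\leq C\vert\nabla\UUU\vert$, the function $F=\vert\nabla f\vert+\vert\HHH\vert f$ is bounded by a combination of monomials of weight $w+1$ and positive degree, with derivatives of order at most $w$. Their squares and their $q$--th powers satisfy the hypotheses of Proposition~\ref{rest}. Thus~\eqref{sup} follows from the third inequality in~\eqref{ms}. Taking $f=\vert\BBB\vert^{s-a}\vert\nabla^a\UUU\vert$, the second inequality in~\eqref{ms} gives
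$$
\Vert f\Vert_2^2\leq C\,\Vol^{2/n}\Vert F\Vert_2^2\leq C\,\Vol^{2/n}Q_{s+1}\,,
$$
and we sum over $a$.
\end{proof}

We show now that the coefficients in~\eqref{nf} are determined near the unit sphere $\SS^n\subset\R^{n+1}\subset\R^{n+m}$. Suppose that $\PP(\SS^n)=0$, that is, $e=0$.

Let $\nu$ be one of the parallel unit normal fields $x,e_{n+2},\dots,e_{n+m}$, and let $\varphi_\eps=x+\eps u\nu+O(\eps^2)$ be a smooth variation of $\SS^n$. Its trace--free second fundamental form is $\eps T_u\nu+O(\eps^2)$, where $T_u$ is the trace--free part of $\nabla^2u$. Hence, by~\eqref{nf},
\begin{equation}\label{second}
\PP(\varphi_\eps)=\eps^2\int_{\SS^n}\langle p_\nu(-\Delta)T_u,T_u\rangle\,d\mu+O(\eps^3)\,,
\end{equation}
where
$$
p_\nu(z)=\sum_{r=0}^sc_rz^r\quad\text{if }\nu\neq x\,,\qquad
p_\nu(z)=\sum_{r=0}^sc_rz^r+\sum_{r=0}^{s-1}d_rz^r\quad\text{if }\nu=x\,.
$$
If $u$ is a spherical harmonic of degree $j$, then $-\Delta u=\lambda_ju$ with $\lambda_j=j(j+n-1)$. Commuting derivatives on the sphere,
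\begin{equation}\label{spec}
-\Delta T_u=(\lambda_j-2n)T_u\,,\qquad
\int_{\SS^n}\vert T_u\vert^2\,d\mu=\frac{n-1}n\,\lambda_j(\lambda_j-n)\int_{\SS^n}u^2\,d\mu\,.
\end{equation}
Letting $j\geq2$ vary, we see that~\eqref{second} determines the polynomials $p_\nu$. When $\PP(\SS^n)=0$ and all the $p_\nu$ are equal to the same polynomial $p$, we say that $\PP$ {\em has symbol $p$}. In this case $d_r=0$ and $\PP\equiv\sum_rc_rE_{s,r}$.

\begin{cor}\label{principle}
Let $\PP$ be a polynomial functional of weight $2s+2$ with $\PP(\SS^n)=0$. Then $\vert\PP\vert\leq CQ_s$. If $\PP$ has a symbol of degree $s$ whose $s+1$ coefficients are all positive, then
\begin{equation}\label{lower}
\PP\geq cQ_s-CX_s\,,
\end{equation}
and there exists $\delta>0$ such that $\PP\geq\frac c2Q_s$ whenever $\Vert\UUU\Vert_n\leq\delta$.
\end{cor}

\begin{proof}
The first claim follows from Propositions~\ref{normal} and~\ref{rest}. We apply the same propositions to $Q_s$, which is a polynomial functional since $\vert\BBB\vert^2=\vert\UUU\vert^2+n\vert\HHH\vert^2$. As $F_{s,r}\leq E_{s,r}$, we get $Q_s\leq C\widetilde Q_s+\frac12Q_s+CX_s$, that is,
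\begin{equation}\label{tilde}
Q_s\leq C(\widetilde Q_s+X_s)\,.
\end{equation}
If all the $c_r$ are positive, then $\PP\geq(\min_rc_r)\widetilde Q_s-\eps Q_s-C_\eps X_s$, and~\eqref{lower} follows for $\eps$ small. The last claim is then a consequence of~\eqref{absorb}.
\end{proof}

\section{M\"obius Invariant Functionals}\label{moeb}

A polynomial functional $\EE$ is {\em M\"obius invariant} if $\EE(\Phi\circ\varphi)=\EE(\varphi)$ for every M\"obius transformation $\Phi$ sending no point of $\varphi(M)$ to infinity. By scaling, its weight is $n=2\ell+2$. An example is $X_\ell$. Another is the Euler characteristic $\chi(M)$, by the Chern--Gauss--Bonnet theorem and~\eqref{gauss}.

Suppose that $M$ contains an open piece of an $n$--plane, and replace it with the graph of $\eps u$, for a smooth function $u$ with compact support. By~\eqref{nf} the functional $\EE$ changes by
$$
\eps^2\kappa\int_{\R^n}\vert\nabla^{n/2+1}u\vert^2\,dx+O(\eps^3)\,,\qquad\kappa=\frac{n-1}n\,c_\ell\,.
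$$
We call $\kappa$ the {\em leading coefficient} of $\EE$. It is not affected by adding multiples of $X_\ell$ or of $\chi$.

\begin{es}\label{exGR}
In the half--space model $\R^{n+m}\times\{r>0\}$ of the hyperbolic space, take a formal minimal submanifold with boundary $M$ at infinity. The energy $\EE_{GR}(M)$ is the coefficient of $\log(1/\tau)$ in the expansion of the volume of its part in $\{\tau<r<r_0\}$, as $\tau\to0$. It is a M\"obius invariant polynomial functional in every codimension, see~\cite{GW,GR}.

We compute its leading coefficient. For the graph of $\eps u$, the part of order $\eps^2$ of the volume is $\frac12\int r^{-n-1}(\vert\nabla v\vert^2+v_r^2)\,dx\,dr$, where
$$
v_{rr}-\frac{n+1}r\,v_r+\Delta v=0\,,\qquad v=u+v_2r^2+\dots+v_nr^n+\omega\,r^{n+2}\log r+\dots
$$
The equation gives $2i(n+2-2i)v_{2i}=\Delta v_{2i-2}$, with $v_0=u$, and $(n+2)\omega=-\Delta v_n$. Integrating by parts, the divergent terms come from $-\frac12\tau^{-n-1}\int vv_r\,dx$ at $r=\tau$, so the coefficient of $\log(1/\tau)$ is $-\frac12\int u\Delta v_n\,dx$. Therefore
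$$
\kappa=\frac{(-1)^{n/2}}{2^{n+1}\,[(n/2)!]^2}\,,
$$
and $(-1)^{n/2}\EE_{GR}$ has positive leading coefficient.
\end{es}

The next proposition says that $\kappa$ determines the whole quadratic part. The recursion in its proof is the standard way to find the spectrum of a conformally covariant operator on the sphere (see~\cite{Bra}). The resulting second variation is also known in the study of entanglement entropy~\cite{Mez}. What we gain from Section~\ref{poly} is that it controls the functional on {\em every} submanifold.

\begin{prop}\label{symbol}
If $\EE$ is M\"obius invariant with leading coefficient $\kappa$, then $\EE_0=\EE-\frac12\chi(M)\,\EE(\SS^n)$ has symbol
\begin{equation}\label{pi}
p(z)=\frac{n\kappa}{n-1}\prod_{i=1}^\ell\bigl(z+2n+i(n-1-i)\bigr)\,.
\end{equation}
\end{prop}

\begin{proof}
The functional $\EE_0$ is M\"obius invariant and vanishes on $\SS^n$. We fix $\nu$ and let $q$ be the symmetric bilinear form such that $q(u,u)$ is the coefficient of $\eps^2$ in~\eqref{second}. By~\eqref{spec}, it is diagonal on spherical harmonics, with eigenvalues
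$$
\alpha_j=\frac{n-1}n\,\lambda_j(\lambda_j-n)\,p_\nu(\lambda_j-2n)\,.
$$
Let $\Phi_t$ be the flow of the conformal vector field $\frac12(1+\vert x\vert^2)e_1-x_1x$. It preserves $\SS^n$, where the field equals $\nabla x_1$. There it satisfies $d\Phi_t(\nu)=\Omega_t\,\nu\circ\Phi_t$, with $\Omega_t=1-tx_1+O(t^2)$. Thus
$$
\Phi_t\circ\varphi_\eps\circ\Phi_t^{-1}=x+\eps u_t\nu+O(\eps^2)\,,\qquad u_t=(\Omega_tu)\circ\Phi_t^{-1}\,,
$$
and $q(u_t,u_t)=q(u,u)$ by invariance. Differentiating at $t=0$ and polarizing,
$$
q(Ku,v)+q(u,Kv)=0\,,\qquad Ku=\langle\nabla x_1,\nabla u\rangle+x_1u\,.
$$
We choose $u={\mathrm{Re}}\,(x_2+\sqrt{-1}\,x_3)^j$ and $v=x_1u$. They are spherical harmonics of degrees $j$ and $j+1$, and $\int x_1uv\,d\mu>0$. From
$$
2\langle\nabla x_1,\nabla u\rangle=\Delta(x_1u)-x_1\Delta u+nx_1u\,,\qquad\lambda_{j+1}-\lambda_j=2j+n\,,
$$
and the analogous identity for $v$, we get
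$$
\int_{\SS^n}vKu\,d\mu=(1-j)\int_{\SS^n}x_1uv\,d\mu\,,\qquad
\int_{\SS^n}uKv\,d\mu=(j+n+1)\int_{\SS^n}x_1uv\,d\mu\,.
$$
Hence $(j-1)\alpha_{j+1}=(j+n+1)\alpha_j$. It follows that, for $j\geq2$, the number $\alpha_j$ is a constant multiple of
$$
(j-1)j\cdots(j+n)=\prod_{i=-1}^\ell(j+i)(j+n-1-i)
=(\lambda_j-n)\lambda_j\prod_{i=1}^\ell\bigl(\lambda_j+i(n-1-i)\bigr)\,.
$$
So $p_\nu$ is a multiple of the product in~\eqref{pi}. For every $\nu$ its coefficient of $z^\ell$ is $c_\ell=n\kappa/(n-1)$, and the claim follows.
\end{proof}

\begin{es}
For $n=4$ and $n=6$ we find, respectively,
\begin{align*}
\EE_0&\equiv\frac{4\kappa}3\int_M\vert\nabla\UUU\vert^2+10\,\vert\HHH\vert^2\vert\UUU\vert^2\,d\mu\,,\\
\EE_0&\equiv\frac{6\kappa}5\int_M\vert\Delta\UUU\vert^2+34\,\vert\HHH\vert^2\vert\nabla\UUU\vert^2+288\,\vert\HHH\vert^4\vert\UUU\vert^2\,d\mu\,.
\end{align*}
\end{es}

To deal with the Euler characteristic we use a known variant of the Chern--Lashof inequality (see~\cite{CL,SX}), whose proof we recall.

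\begin{prop}\label{topology}
Every submanifold satisfies $\vert\chi(M)-2\vert\leq CX_\ell$.
\end{prop}

\begin{proof}
For almost every unit vector $v$ the function $\langle\varphi,v\rangle$ is Morse. Let $N(v)$ be the number of its critical points of index different from $0$ and $n$. As $M$ is connected and $n$ is even, the Morse inequalities with ${\mathbb Z}_2$ coefficients give $\vert\chi(M)-2\vert\leq N(v)$.

At these points $v$ is normal and the Hessian $\langle\BBB,v\rangle$ is indefinite. Hence $\vert\langle\HHH,v\rangle\vert\leq\vert\UUU\vert$ and $\vert\det\langle\BBB,v\rangle\vert\leq2^n\vert\UUU\vert^n$. This determinant is, up to the sign, the Jacobian of the Gauss map of the unit normal bundle, so the area formula yields $\int N(v)\,dv\leq CX_\ell$.
\end{proof}

\begin{teo}\label{main}
Let $n\geq4$ be even and let $\EE$ be a M\"obius invariant polynomial functional with positive leading coefficient, for instance $(-1)^{n/2}\EE_{GR}$. There are positive constants $c$, $C$, $\delta$, depending only on $\EE$, such that every submanifold satisfies
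\begin{equation}\label{mainineq}
cQ_\ell-C\int_M\vert\UUU\vert^n\,d\mu\leq\EE(M)-\EE(\SS^n)\leq CQ_\ell\,.
\end{equation}
Moreover:
\begin{enumerate}
\item If $\Vert\UUU\Vert_n\leq\delta$, then $\EE(M)-\EE(\SS^n)\geq\frac c2Q_\ell$.
\item For $\beta\geq C$, the M\"obius invariant functional $\WW=\EE+\beta\int_M\vert\UUU\vert^n\,d\mu$ satisfies
$$
\WW(M)\geq\WW(\SS^n)+cQ_\ell\,,
$$
and its minimizers are exactly the round spheres.
\item For such $\beta$, the three quantities
$$
1+\WW(M)-\WW(\SS^n)\,,\quad
\int_M\vert\nabla^{n/2-1}\BBB\vert^2+\vert\BBB\vert^n\,d\mu\,,\quad
\int_M\vert\nabla^{n/2+2}\eta\vert^2\,d\mu
$$
bound each other, up to factors depending only on $\EE$ and $\beta$.
\end{enumerate}
\end{teo}

In the last integral the derivatives are Euclidean and, as in~\cite{EM}, $\eta$ is the squared distance from a small embedded piece of the submanifold.

\begin{proof}
All the coefficients of the polynomial~\eqref{pi} are positive. By Corollary~\ref{principle}, we have $cQ_\ell-CX_\ell\leq\EE_0\leq CQ_\ell$. Since
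$$
\EE(M)-\EE(\SS^n)=\EE_0(M)+\tfrac12(\chi(M)-2)\,\EE(\SS^n)\,,
$$
Proposition~\ref{topology} gives~\eqref{mainineq}. Then~(1) follows from~\eqref{absorb}. So does~(2) from~\eqref{mainineq}, because $Q_\ell$ vanishes only on totally umbilic submanifolds, that is, on round spheres.

We prove~(3). The first quantity is comparable to $1+Q_\ell$. The polynomial functional $\vert\SS^n\vert\chi(M)/2-\int_M\vert\HHH\vert^n\,d\mu$ vanishes on $\SS^n$, so Corollary~\ref{principle} and Proposition~\ref{topology} imply $\Vert\HHH\Vert_n^n\leq C(1+Q_\ell)$. As $\vert\nabla^\ell\BBB\vert\leq C\vert\nabla^\ell\UUU\vert$, the second quantity is at most $C(1+Q_\ell)$.

Conversely, the first inequality in~\eqref{ms} with $f=1$ gives $\Vert\BBB\Vert_n\geq c$. Furthermore, if $\sum_{i=1}^N(a_i+1)=n$ and $a_i\leq\ell$, H\"older's inequality and~\eqref{ham} yield
\begin{equation}\label{holder}
\int_M\prod_{i=1}^N\vert\nabla^{a_i}\BBB\vert\,d\mu\leq
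C\bigl(\Vert\nabla^\ell\BBB\Vert_2^2\bigr)^\theta\bigl(\Vert\BBB\Vert_n^n\bigr)^{1-\theta}\,,\qquad
\theta=\frac{n-N}{n-2}\,.
\end{equation}
Hence $1+Q_\ell$ is bounded by a multiple of the second quantity.

Finally, let $k=n/2+2$. By~\cite[Corollary~2.4 and Proposition~2.6]{EM} the following holds on $M$:
\begin{itemize}
\item $\nabla^k\eta$ is a polynomial in $\BBB$ and its derivatives up to the order $k-3=\ell$, of weight $n/2$ by scaling;
\item its component with one normal and $k-1$ tangent arguments is $-2\nabla^\ell\BBB$, plus products of at least two factors;
\item $\vert\nabla^k\eta\vert^2\geq c\vert\BBB\vert^{2k-4}=c\vert\BBB\vert^n$.
\end{itemize}
The first fact and~\eqref{holder} bound the third quantity by the second. For the squares of the products we have $\theta<1$ in~\eqref{holder}, so the second fact gives
$$
\Vert\nabla^\ell\BBB\Vert_2^2\leq C\int_M\vert\nabla^k\eta\vert^2\,d\mu+\tfrac12\Vert\nabla^\ell\BBB\Vert_2^2+C\Vert\BBB\Vert_n^n\,.
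$$
The opposite bound now follows from the third fact.
\end{proof}

\begin{rem}
The condition $\kappa>0$ is necessary. If $\kappa\leq0$, Propositions~\ref{rest}, \ref{symbol} and~\ref{topology} give $\EE(M)-\EE(\SS^n)\leq\eps Q_\ell+C_\eps X_\ell$ for every $\eps>0$. There are perturbations of $\SS^n$, small in $C^2$, with $Q_\ell$ arbitrarily large. Thus, no choice of $\beta$ can solve Problem~\ref{problem}.
\end{rem}

\section{Flows by M\"obius Invariant Functionals}\label{flows}

Integrating by parts in the first variation, the $L^2$ gradient of a polynomial functional of weight $w$ is a normal vector field given by a combination of terms of weight $w+1$. Let $\EE$ be as in Theorem~\ref{main} and let $G$ be its gradient. By the definition of $\kappa$,
$$
G=-2n\kappa\,(-\Delta)^{n/2}\HHH+\dots
$$
where the dots contain at most $n-2$ derivatives of $\BBB$. Moreover, $G$ vanishes on $\SS^n$ by~\eqref{nf} applied to $\EE_0$, so all its terms have positive degree.

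Written for normal graphs over the initial submanifold, the gradient flow
\begin{equation}\label{flow}
\frac{\partial\varphi}{\partial t}=-G
\end{equation}
is a quasilinear parabolic system with scalar principal part $-2\kappa(-\Delta)^{n/2+1}$. Therefore, it has a unique smooth solution on a maximal interval $[0,T)$, see~\cite{HP,MM} and~\cite[Section~3]{EM}.

\begin{teo}\label{flowteo}
Let $\EE$ be as in Theorem~\ref{main}. There exists $\delta_0>0$ with the following properties.
\begin{enumerate}
\item Every critical point of $\EE$ with $\Vert\UUU\Vert_n\leq\delta_0$ is a round sphere.
\item If $Q_\ell\leq\delta_0$ at $t=0$, then $T=+\infty$ and $\varphi_t$ converges smoothly, at an exponential rate, to a round sphere.
\end{enumerate}
In particular, the flow of $\WW$ converges to a round sphere as soon as $\WW(\varphi_0)$ is close enough to the minimum $\WW(\SS^n)$.
\end{teo}

The proof rests on one more computation of symbols. Let $\PP_1$, $\PP_2$ have weights $2s_1+2$, $2s_2+2$, symbols $p_1$, $p_2$ and gradients $G_1$, $G_2$. By~\eqref{nf} and~\eqref{spec}, if $u$ is a spherical harmonic of degree $j$, on the variation $\varphi_\eps$ of the sphere we have
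$$
G_i=2\eps\,\frac{n-1}n\,\lambda_j(\lambda_j-n)\,p_i(\lambda_j-2n)\,u\nu+O(\eps^2)\,.
$$
Comparing with~\eqref{second}, the functional $\int_M\langle G_1,G_2\rangle\,d\mu$, of weight $2(s_1+s_2+2)+2$, has symbol
$$
\frac{4(n-1)}n\,(z+n)(z+2n)\,p_1(z)\,p_2(z)\,.
$$
If all the coefficients of $p_1$ and $p_2$ are positive, the same is true for this polynomial, and Corollary~\ref{principle} applies.

We take $\PP_1=\EE_0$, whose gradient is $G$. As $\PP_2$ we take either $\EE_0$ or $\widetilde Q_s$, whose symbol is $1+z+\dots+z^s$. This gives
\begin{equation}\label{diss}
\int_M\vert G\vert^2\,d\mu\geq cQ_n-CX_n
\end{equation}
and, along the flow, for every $s\geq1$,
\begin{equation}\label{higher}
\frac{d\,}{dt}\widetilde Q_s\leq-cQ_{s'}+CX_{s'}\,,\qquad s'=s+\ell+2\,.
\end{equation}
By~\eqref{absorb} we can fix $\delta_1\in(0,\delta]$ such that, when $\Vert\UUU\Vert_n\leq\delta_1$, the terms containing $X$ are absorbed in~\eqref{diss}, and also in~\eqref{tilde} and~\eqref{higher} for $s=n+1$. Then claim~(1) follows from~\eqref{diss}.

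\smallskip

We turn to claim~(2), starting with the estimates which keep the geometry under control. As long as $\Vert\UUU\Vert_n\leq\delta_1$, Theorem~\ref{main} and the monotonicity of $\EE$ give
$$
\Vert\UUU\Vert_n^n\leq Q_\ell\leq C\bigl(\EE(\varphi_t)-\EE(\SS^n)\bigr)
\leq C\bigl(\EE(\varphi_0)-\EE(\SS^n)\bigr)\leq C\delta_0\,.
$$
If $\delta_0$ is small, by continuity $\Vert\UUU\Vert_n<\delta_1$ on the whole of $[0,T)$. In particular, $\EE(\varphi_t)\geq\EE(\SS^n)$ and $\frac{d}{dt}\EE\leq-cQ_n$.

The derivative of the volume is $n\int_M\langle\HHH,G\rangle\,d\mu$, a polynomial functional of weight $2(\ell+1)+2$ vanishing on $\SS^n$. Using Corollary~\ref{principle} and then $n/2$ times the second inequality in~\eqref{absorb}, we obtain
$$
\Bigl\vert\frac{d\,}{dt}\Vol\Bigr\vert\leq CQ_{\ell+1}\leq C\,\Vol\,Q_n\leq-C\,\Vol\,\frac{d\,}{dt}\EE\,.
$$
Hence the volume stays between two positive constants. From now on the constants may depend on $\varphi_0$ and on $s$, but not on time.

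By~\eqref{absorb} we now have $\widetilde Q_s\leq CQ_s\leq CQ_{s'}$. For $s=n+1$, inequality~\eqref{higher} becomes $\frac{d}{dt}\widetilde Q_{n+1}\leq-c\widetilde Q_{n+1}$. Therefore $Q_{n+1}\leq Ce^{-ct}$ by~\eqref{tilde}, and~\eqref{sup} with $f=\vert\UUU\vert$ gives
$$
\sup_M\vert\UUU\vert\leq Ce^{-ct}\,.
$$
Consequently every $X_s$ decays exponentially, and~\eqref{higher} yields
$$
\frac{d\,}{dt}\widetilde Q_s\leq-c\widetilde Q_s+Ce^{-ct}
$$
for all $s$. Using~\eqref{tilde} and~\eqref{sup} once more, we conclude that every monomial of positive degree is bounded on $[0,T)$ by some $Ce^{-ct}$.

This applies to all the derivatives $\nabla^aG$, to $\partial_tg=2\langle\BBB,G\rangle$ and to
$$
\partial_t\vert\BBB\vert^2=\BBB*\nabla^2G+\BBB*\BBB*\BBB*G\,.
$$
Thus the metrics are uniformly equivalent, $\BBB$ is bounded with all its covariant derivatives, and $G$ decays exponentially with all its covariant derivatives. By the usual induction on the order of differentiation (see~\cite[Section~14]{Ham} and~\cite[Section~4]{KS2}), the derivatives of $\partial_t\varphi$ in fixed coordinates decay exponentially too. So $\varphi_t$ converges smoothly to an immersion as $t\to T$.

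If $T$ were finite the flow could be continued, hence $T=+\infty$. The limit has $\UUU=0$ and is a round sphere. The last statement of Theorem~\ref{flowteo} follows by applying claim~(2) to $\WW$, since $cQ_\ell\leq\WW(M)-\WW(\SS^n)$. The proof is complete.

\smallskip

Two facts have replaced the supercritical bound on the curvature which is available in~\cite{EM}. The first is that the pure power $X_s$ dominates, together with a small part of $Q_s$, everything which is more than quadratic in $\UUU$. The second is that the quadratic part of a M\"obius invariant is a product of positive factors, so its sign can be found without ever computing the integrand.

\bigskip

We end with a question which our method leaves open. The constant $\beta$ comes from interpolation inequalities and is not optimal, and the term $\beta\int_M\vert\UUU\vert^n\,d\mu$ is what makes $\WW$ bounded from below. Theorem~\ref{main} shows that minimizing sequences of $\WW$, on any fixed manifold, are bounded in the critical norm~\eqref{crit}, but it does not exclude that their curvature concentrates.

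\smallskip

{\em Does $\WW$ attain its infimum among the immersions of a given manifold, for instance $\SS^1\times\SS^{n-1}$, as the Willmore energy does among tori?}

\end{document}
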